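\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sing}{\mathrm{s}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dist}{\mathsf d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\var}{\operatorname{Var}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Noise sensitivity for the eigenvectors of a random graph\\ with constant average degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
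\begin{document}
\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of an Erd\H{o}s--R\'enyi graph with $N$ vertices and fixed average degree $d$, and resample $k$ of its entries at random. We describe the effect on all but $o(N)$ of the eigenvectors. The answer is dictated by the spectral type of the Poisson Galton--Watson tree. At energies where the tree has absolutely continuous spectrum, an eigenvector becomes almost orthogonal to every new eigenvector as soon as $k/N\to\infty$, that is, as soon as the number of modified edges diverges. If moreover $k=o(N^2)$, its squared overlaps with the new eigenvectors follow a Cauchy law whose width is an explicit multiple of $k/N^2$. At all other energies, it spreads over a window of width $o(k/N^2)$. This is a rigorous form of the Thouless criterion, valid for every $d$. For large $d$, the first alternative holds for a proportion of eigenvectors close to one.
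\end{abstract}

\section{Introduction}

A function of many independent variables is \emph{noise sensitive} if resampling a small fraction of them suffices to decorrelate its value. The notion is due to Benjamini, Kalai and Schramm \cite{BKS}, and its relation to anomalously small fluctuations is developed in \cite{Cha}. For the top eigenvector of an $N\times N$ Wigner matrix, Bordenave, Lugosi and Zhivotovskiy \cite{BLZ} located the threshold at $N^{5/3}$ resampled entries. Bordenave and Lee \cite{BL} found the same threshold for sparse matrices and for the second eigenvector of Erd\H{o}s--R\'enyi graphs with average degree $d\ge N^{2/9}$. They conjectured that it persists for $d\geq N^{\eps}$, and they predicted a threshold of order $N$ in the bulk. Zhu and Kunisky \cite{ZK} have since studied other eigenvectors, variance profiles and dependent resampling.

These works start from estimates on eigenvalue fluctuations, eigenvalue gaps and delocalization. We consider here graphs of \emph{constant} average degree, for which no uniform picture of this kind can hold. A positive proportion of the eigenvectors have finite support and their eigenvalues are dense in $\R$ \cite{Sal}, while the limiting spectral measure has a continuous part for every $d>1$ \cite{BSV}. One has first to find out which eigenvectors are sensitive.

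Physics suggests an answer. Edwards and Thouless \cite{ET} proposed to distinguish extended from localized states by comparing their response to a small perturbation with the level spacing. We prove a criterion of this type, with edge resampling as the perturbation: the sensitive eigenvectors are exactly those which account for the absolutely continuous spectrum of the limiting tree. We also compute the scaling limit of their overlaps.

\subsection{Definition and main results}

Throughout, $d>0$ is fixed, $p=d/N$, and $A$ is the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\mathbb G(N,p)$. Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_N$, and $v_1,\dots,v_N$ is an orthonormal basis of eigenvectors, chosen by any fixed rule.

\begin{defi}[Resampling procedure]
For $1\le k\le\binom N2$, choose uniformly a set of $k$ pairs of vertices, and let $A^{[k]}$ be obtained from $A$ by replacing the corresponding entries with independent copies. Denote its eigenvalues and eigenvectors by $\lambda_j^{[k]}$ and $v_j^{[k]}$. With $t=k/\binom N2$, the \emph{overlap profile} of $v_i$ is the probability measure
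\[
\sigma_i=\sum_{j=1}^N\langle v_i,v_j^{[k]}\rangle^2\,\delta_{(\lambda_j^{[k]}-\lambda_i)/t}.
\]
\end{defi}

The expected number of edges added or removed is asymptotic to $2dk/N$. In particular, if $k=o(N)$ then $A^{[k]}=A$ with high probability.

Let $T$ be the Galton--Watson tree with Poisson$(d)$ offspring and root $o$. Let $\mu_o=\mu_o^{\ac}+\mu_o^{\sing}$ be the Lebesgue decomposition of the spectral measure of its adjacency operator at $o$. We set
\[
\mu=\E\mu_o,\qquad \mu_{\ac}=\E\mu_o^{\ac},\qquad \mu_{\sing}=\E\mu_o^{\sing}.
\]
The measure $\mu$ is the limit of the empirical eigenvalue distribution of $A$. Note that $\mu_\sing$ need not be singular. We will show that $\mu_\ac$ and $\mu_\sing$ are the restrictions of $\mu$ to a Borel set $\cA$ and to its complement (Proposition \ref{prop:tree}).

Our first two results are complementary. In both, $f\ge0$ is bounded and continuous.

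\begin{thm}[Noise sensitivity]\label{thm:sens}
If $k/N\to\infty$, then
\[
\limsup_{N\to\infty}\ \E\,\frac1N\sum_{i=1}^N f(\lambda_i)\max_{j}\langle v_i,v_j^{[k]}\rangle^2\le\int f\,d\mu_\sing .
\]
\end{thm}

\begin{thm}[Noise stability]\label{thm:stab}
If $k=o(N^2)$, then for every $\eps>0$,
\[
\liminf_{N\to\infty}\ \E\,\frac1N\sum_{i=1}^N f(\lambda_i)\,\sigma_i([-\eps,\eps])\ge\int f\,d\mu_\sing .
\]
\end{thm}

Thus the absolutely continuous part of the spectrum contributes no persistent overlap once the number of modified edges diverges. On the singular part, a bounded number of modifications leaves a typical eigenvector within an energy window of width $o(1/N)$.

To describe the profiles, let $X(z)=\int(x-z)^{-1}d\mu_o(x)$ for $z$ in the upper half-plane $\HH$, and let $X(E)=\lim_{\eta\downarrow0}X(E+\ii\eta)$. The density of $\mu_\ac$ is $\rho(E)=\pi^{-1}\E\Im X(E)$. For $E\in\cA$, with $X_1,X_2$ independent copies of $X(E)$, we define
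\begin{equation}\label{eq:Gamma}
\Gamma(E)=\frac{2d}{\pi\rho(E)}\ \E\,\frac{\Im X_1\,\big(\Im X_2+|X_2|^2\Im X_1\big)}{|1-X_1X_2|^2}.
\end{equation}
The fraction inside the expectation is at most $1$, and $0<\Gamma(E)<\infty$. For $E\notin\cA$ we set $\Gamma(E)=0$. Let $\cC_\gamma$ be the Cauchy law with density $\gamma/(\pi(x^2+\gamma^2))$, and $\cC_0=\delta_0$. The space $\mathcal P(\R)$ of probability measures is given the weak topology.

\begin{thm}[Scaling limit of the overlaps]\label{thm:main}
If $k/N\to\infty$ and $k=o(N^2)$, then for every bounded continuous $\Psi$ on $\R\times\mathcal P(\R)$,
\[
\frac1N\sum_{i=1}^N\Psi(\lambda_i,\sigma_i)\longrightarrow\int\Psi\big(E,\cC_{\Gamma(E)}\big)\,d\mu(E)\qquad\text{in probability.}
\]
\end{thm}

In particular, the tree has absolutely continuous spectrum in an open interval if and only if a positive proportion of the eigenvectors in that interval spread at the scale $t$. The theorems do not say for which $d$ this occurs. Arras and Bordenave \cite{AB} proved that it does for large $d$. In fact $\mu_\ac(\R)\to1$ as $d\to\infty$; we include a proof in Section \ref{sec:large}. Theorem \ref{thm:sens} then gives the following.

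\begin{cor}\label{cor:large}
For every $\eps>0$ there is $d_0$ such that, if $d\ge d_0$ is fixed and $k/N\to\infty$,
\[
\limsup_{N\to\infty}\E\,\frac1N\sum_i\max_j\langle v_i,v_j^{[k]}\rangle^2\le\eps .
\]
\end{cor}

Here is a heuristic for the threshold. One edge couples two extended eigenvectors with strength of order $1/N$, which is also the level spacing. By Fermi's golden rule, $m$ modified edges should spread an eigenvector over about $m$ levels, with a Lorentzian profile. This is the Breit--Wigner law \cite{Wig}; for dense perturbations see \cite{ABB,Ben,CEHK}. At constant degree a single edge is not a weak perturbation, and its repeated scattering produces the denominator in \eqref{eq:Gamma}.

The difficulty is that convergence to the tree describes only a fixed energy resolution, whereas we need every resolution down to $1/N$. We bridge this gap with a conservation identity (Lemma \ref{lem:transport}). It shows that the resolvent changes by a \emph{summable} amount from one dyadic scale to the next. The same identity controls the products of resolvents which encode the overlaps.

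Several ingredients have precedents. Hyperbolic contraction and fluctuation arguments for the tree recursion appear in \cite{FHS,ASW,AB}. The weights in Lemma \ref{lem:transport} are those of the Markov chain used by Anantharaman and Sabri \cite{AS} for quantum ergodicity. Section \ref{sec:tree} uses a lower tail bound for $\Im X$ in the spirit of \cite{AW}, and an independence argument in the spirit of \cite{SW}. We do not use the recent bulk universality theorems for regular graphs of fixed degree \cite{HHW,OAI} or for Erd\H{o}s--R\'enyi graphs of polylogarithmic degree \cite{HK}.

\begin{remark*}
Our statements allow $o(N)$ exceptional indices. They say nothing about the extreme eigenvectors, which are the subject of \cite{BL}. On the singular part, stability is proved for an energy window and not for a single new eigenvector.
\end{remark*}

\paragraph{Organization of the paper.}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:high} reduces the theorems to three lemmas, which are proved in Sections \ref{sec:stab} and \ref{sec:sens}. Section \ref{sec:res} contains the resolvent estimates, and Section \ref{sec:tree} the results on the infinite tree.

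\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants which do not depend on $N$. We write $A^{+e}$ and $A^{-e}$ for the graph $A$ with the edge $e$ forced to be present or absent.

\subsection{Variance and noise sensitivity}

Let $F$ be a function of the graph with values in a finite-dimensional Hilbert space. Let $F=\sum_SF_S$ be its Hoeffding decomposition, indexed by sets $S$ of pairs \cite[Chapter 8]{OD}. If $A'$ is obtained by resampling an independent random set $\mathcal R$ of pairs, then
\begin{equation}\label{eq:hoeff}
\E\langle F(A),\tilde F(A')\rangle=\sum_S\PP(S\cap\mathcal R=\emptyset)\,\E\langle F_S,\tilde F_S\rangle .
\end{equation}
This form is positive semidefinite, and it decreases when $\mathcal R$ grows. If each pair belongs to $\mathcal R$ with probability at most $t$, then $\PP(S\cap\mathcal R\neq\emptyset)\le t|S|$. Hence
\begin{equation}\label{eq:poinc}
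\E\|F(A)-F(A')\|^2\le2tp\sum_e\E\|F(A^{+e})-F(A^{-e})\|^2 .
\end{equation}

\subsection{The limiting tree and a local law}

Let $G(z)=(A-z)^{-1}$ with $z=E+\ii\eta\in\HH$. We use constantly that
\begin{equation}\label{eq:ward}
\eta\|Ge_u\|^2=\Im G_{uu},\qquad\int\Im G_{uu}(E+\ii\eta)\,dE=\pi .
\end{equation}
If $s$ is the Stieltjes transform of a positive measure of mass $m$, the weak type inequality gives
\begin{equation}\label{eq:weak}
\big|\{E:|s(E+\ii\eta)|>L\}\big|\le Cm/L,
\end{equation}
and $-1/(z+s(z))$ is the Stieltjes transform of a probability measure.

We need the following known facts. The adjacency operator of $T$ is almost surely essentially self-adjoint, and
\begin{equation}\label{eq:rec}
X(z)=-\Big(z+\sum_{c}X_c(z)\Big)^{-1},
\end{equation}
where the $X_c$ are the independent copies of $X$ attached to the children of the root. For fixed $z\in\HH$, the empirical distribution of $(G_{uu}(z))_u$ converges in probability to the law of $X(z)$, and the empirical eigenvalue distribution converges in probability to $\mu$ \cite{BLe,BLS}. Finally $T$ is unimodular, so a property which holds almost surely at the root holds almost surely at every vertex \cite[Lemma 2.3]{AL}.

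\begin{prop}[Separation of spectral types]\label{prop:tree}
There is a Borel set $\cA\subset\R$ with the following properties.
\begin{itemize}
\item[(i)] Almost surely $\mu_o^\sing(\cA)=0$ and $\mu_o^\ac(\R\setminus\cA)=0$.
\item[(ii)] For $E\in\cA$ we have $0<\rho(E)<\infty$. Almost surely, $X(E)$ exists, is finite and nonzero, and lies in $\HH$ exactly when $T$ is infinite. Two independent copies satisfy $X_1X_2\neq1$ almost surely.
\end{itemize}
\end{prop}

We call $B\subset\cA$ \emph{regular} if it is compact, has positive Lebesgue measure, and $\rho$ and $1/\rho$ are bounded on it. Regular sets exhaust $\cA$ up to a null set. (If $\cA$ is null, we take $B=\emptyset$ in Section \ref{sec:high}.) We write $\PP_B$ and $\E_B$ when the energy $E$ is uniform on $B$ and independent of the graphs.

\begin{prop}[Local law]\label{prop:local}
Let $B$ be regular, $\eta\to0$ and $N\eta\to\infty$. Under $\PP_B$, the following hold.
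\begin{itemize}
\item[(i)] If also $\eta'\to0$ and $N\eta'\to\infty$, then $G_{11}(E+\ii\eta)-G_{11}(E+\ii\eta')\to0$ in probability.
\item[(ii)] For bounded continuous $\phi$, $\frac1N\sum_u\phi(G_{uu}(E+\ii\eta))-\E\phi(X(E))\to0$ in probability.
\item[(iii)] $\Im G_{11}(E+\ii\eta)$ is uniformly integrable. Hence $\frac1{\pi N}\Im\Tr G(E+\ii\eta)-\rho(E)\to0$ in $L^1$.
\end{itemize}
\end{prop}

Set $\rho_N(E,\eta)=\frac1{\pi N}\E\Im\Tr G(E+\ii\eta)$. Whenever $\eta\to0$, the measure $\rho_N\,dE$ converges weakly to $\mu$. Under the assumptions of the proposition, its restrictions to $B$ and to $B^c$ therefore converge to those of $\mu$.

\section{High-level proof of the main results}\label{sec:high}

A prime refers to the resampled graph.

\subsection{Proof of Theorem \ref{thm:stab}}

\begin{lem}\label{lem:stab}
Suppose that each pair is resampled with probability at most $t$. Then
\[
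\frac\eta N\,\E\|G(z)-G'(z)\|_\HS^2\le\frac{dt}{\eta}\,h_N(E,\eta),
\]
where $0\le h_N\le8$ and $\int h_N\,dE\le C$. If $\eta\to0$, then $\int_{[-R,R]\setminus\cA}h_N\,dE\to0$ for every $R$.
\end{lem}

We have $\|G-G'\|_\HS^2=\sum_{i,j}\langle v_i,v'_j\rangle^2|(\lambda_i-z)^{-1}-(\lambda'_j-z)^{-1}|^2$. Integrating, we find for $\eta=at$
\begin{equation}\label{eq:spread}
\frac\eta{2\pi N}\int\|G-G'\|_\HS^2\,dE=\frac1N\sum_i\int\frac{x^2}{x^2+4a^2}\,d\sigma_i(x).
\end{equation}
With $a=L$, Lemma \ref{lem:stab} gives
\begin{equation}\label{eq:tail}
\E\,\frac1N\sum_i\sigma_i(\{|x|>L\})\le C/L .
\end{equation}

By tightness we may assume that $f$ has compact support. Fix $a>0$. Since $t\to0$, the bound \eqref{eq:tail} allows us to insert $f(E)$ on the left of \eqref{eq:spread} and $f(\lambda_i)$ on the right, with an error $o(1)$ in expectation.

Let $B$ be regular. On $B$, positivity in \eqref{eq:hoeff} gives $\frac\eta{2\pi N}\E\|G-G'\|^2_\HS\le\rho_N$. As $B$ is closed, its contribution has upper limit at most $\int_Bf\,d\mu\le\int f\,d\mu_\ac$. By Lemma \ref{lem:stab}, the contribution of $B^c$ is at most $Ca^{-1}\int_{\cA\setminus B}f\,dE+o(1)$. Letting $B$ exhaust $\cA$, we obtain
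\[
\limsup\E\,\frac1N\sum_if(\lambda_i)\,\sigma_i(\{|x|>\eps\})\le(1+4a^2/\eps^2)\int f\,d\mu_\ac .
\]
It remains to let $a\to0$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $s_\sigma$ and $\hat\sigma$ be the Stieltjes and Fourier transforms of $\sigma$. The weak topology is metrized by
\[
\dist(\sigma,\sigma')^2=\frac1\pi\int|s_\sigma(x+\ii)-s_{\sigma'}(x+\ii)|^2dx=2\int_0^\infty|\hat\sigma(u)-\hat\sigma'(u)|^2e^{-2u}du .
\]
In particular,
\begin{equation}\label{eq:dcauchy}
\dist(\cC_\gamma,\cC_{\gamma'})^2=\frac1{1+\gamma}+\frac1{1+\gamma'}-\frac4{2+\gamma+\gamma'} .
\end{equation}

It is convenient to resample the pairs independently, each with probability $1-e^{-t}$. This amounts to replacing $k$ by a binomial variable $k'$ with $\E|k'-k|=o(k)$. Couple the two sets of pairs so that one contains the other. By Lemma \ref{lem:stab}, the two profiles satisfy
\[
\E\,\frac1N\sum_i\dist(\sigma_i^{[k]},\sigma_i^{[k']})^2\le\frac t{\pi N}\int\E\|G^{[k]}(E+\ii t)-G^{[k']}(E+\ii t)\|_\HS^2\,dE\le C\,\frac{\E|k'-k|}k\to0.
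\]
From now on, $A'$ denotes this independent resampling, with $t\to0$ and $Nt\to\infty$. For $w\in\HH$ we write
\[
G_w=G(E+tw),\qquad G'_w=G'(E+tw).
\]
The next two lemmas are the core of the proof. In both, $B$ is regular.

\begin{lem}[Two resolvents]\label{lem:two}
For fixed $a,b>0$,
\[
\int_B\Big|\frac t{\pi N}\Re\E\Tr G_{\ii b}^*G'_{\ii a}-\frac{2\rho(E)}{a+b+\Gamma(E)}\Big|\,dE\to0 .
\]
\end{lem}

\begin{lem}[Concentration]\label{lem:conc}
For fixed $L$,
\[
\frac tN\int_B\E\sum_{i:|\lambda_i-E|\le Lt}\var\big(\langle v_i,G'_\ii v_i\rangle\,\big|\,A\big)\,dE\to0 .
\]
\end{lem}

We claim that for every $\gamma\ge0$ and every continuous $f\geq 0$ with compact support,
\begin{equation}\label{eq:key}
\limsup\E\,\frac1N\sum_if(\lambda_i)\,\dist(\sigma_i,\cC_\gamma)^2\le\int f\,\dist(\cC_{\Gamma},\cC_\gamma)^2\,d\mu .
\end{equation}
By a change of variables,
\[
\dist(\sigma_i,\cC_\gamma)^2=\frac t\pi\int\big|\langle v_i,(G'_\ii-G_{\ii(1+\gamma)})v_i\rangle\big|^2dE .
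\]
Jensen's inequality and \eqref{eq:tail} give
\begin{equation}\label{eq:far}
\frac tN\int\E\sum_{i:|\lambda_i-E|>Lt}|\langle v_i,G'_\ii v_i\rangle|^2\,dE\le C/L ,
\end{equation}
and the same bound is immediate for $G_{\ii(1+\gamma)}$. Hence the expectation in \eqref{eq:key} equals $\int f\Delta_N\,dE+o(1)$, where
\[
\Delta_N(E)=\frac t{\pi N}\E\sum_i\big|\langle v_i,(G'_\ii-G_{\ii(1+\gamma)})v_i\rangle\big|^2 .
\]

On $B$ we expand the square. Since $G$ is diagonal in the basis $(v_i)$, the cross term is a trace. By Lemma \ref{lem:two}, it converges in $L^1(B)$ to $-4\rho/(2+\gamma+\Gamma)$. By Proposition \ref{prop:local}(iii), the square of the second term converges to $\rho/(1+\gamma)$.

By \eqref{eq:far} and Lemma \ref{lem:conc}, we may replace $G'_\ii$ in the remaining term by $\E[G'_\ii|A]$, up to an error which vanishes as $N\to\infty$ and then $L\to\infty$. This term is then at most
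\[
\frac t{\pi N}\E\big\|\E[G'_\ii|A]\big\|_\HS^2=\frac t{\pi N}\E\Tr (G''_\ii)^*G'_\ii ,
\]
where $A''$ is a conditionally independent copy of $A'$ given $A$. The pair $(A'',A')$ is a resampled pair with parameter $2t$. Lemma \ref{lem:two} with $a=b=1/2$ gives the limit $\rho/(1+\Gamma)$. In view of \eqref{eq:dcauchy},
\[
\limsup\int_Bf\Delta_N\,dE\le\int_Bf\,\dist(\cC_\Gamma,\cC_\gamma)^2\,d\mu .
\]

On $B^c$, Lemma \ref{lem:stab} allows us to replace $G'_\ii$ by $G_\ii$, with an error that vanishes as $N\to\infty$ and then $B$ exhausts $\cA$. By the resolvent identity,
\[
\frac t{\pi N}\E\|G_\ii-G_{\ii(1+\gamma)}\|_\HS^2=\rho_1+\frac{\rho_2}{1+\gamma}-\frac{2(\rho_1+\rho_2)}{2+\gamma},
\]
where $\rho_1=\rho_N(E,t)$ and $\rho_2=\rho_N(E,(1+\gamma)t)$. The integral against $f$ over $B^c$ tends to $\dist(\cC_0,\cC_\gamma)^2\int_{B^c}f\,d\mu$. This proves \eqref{eq:key}.

Fix $\delta>0$. By Lusin's theorem, there are finitely many continuous functions $f_\ell\ge0$ with compact support and constants $\gamma_\ell\geq0$ such that
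\[
\sum_\ell f_\ell\le1,\qquad\int\sum_\ell f_\ell\,d\mu\ge1-\delta,\qquad\sum_\ell\int f_\ell\,\dist(\cC_\Gamma,\cC_{\gamma_\ell})^2d\mu\le\delta .
\]
It suffices to treat bounded Lipschitz $\Psi$. By \eqref{eq:key}, $\frac1N\sum_i\Psi(\lambda_i,\sigma_i)$ is within $C\sqrt\delta+o(1)$ in $L^1$ of $\frac1N\sum_{i,\ell}f_\ell(\lambda_i)\Psi(\lambda_i,\cC_{\gamma_\ell})$. The latter converges in probability to a number within $C\sqrt\delta$ of the claimed limit. \qed

\subsection{Proof of Theorem \ref{thm:sens}}

The mass of the largest atom is an upper semicontinuous function on $\mathcal P(\R)$. It vanishes at $\cC_\gamma$ for $\gamma>0$. Hence Theorem \ref{thm:main} gives the result when $k=o(N^2)$.

In general, choose $k'\le k$ with $k'/N\to\infty$ and $k'=o(N^2)$. For continuous $0\le g\le1$, set $\Xi_g(A)=\sum_ig(\lambda_i)v_i^{\otimes4}$. Then $\|\Xi_1\|^2=N$. By the Cauchy--Schwarz inequality and monotonicity in \eqref{eq:hoeff},
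\[
\E\,\frac1N\sum_{i,j}g(\lambda_i)\langle v_i,v_j^{[k]}\rangle^4\le\Big(\frac1N\E\langle\Xi_g(A),\Xi_g(A^{[k']})\rangle\Big)^{1/2}\le\Big(\int g\,d\mu_\sing\Big)^{1/2}+o(1).
\]
The upper limit in the theorem is therefore at most $\|f\|_\infty(\int g\,d\mu_\sing)^{1/4}+\int f(1-g)\,d\mu$. We let $g$ tend to $1_\cA$ in $L^1(\mu)$. \qed

\section{Noise stability of the singular part}\label{sec:stab}

\subsection*{Proof of Lemma \ref{lem:stab}}

Let $G^\pm$ be the resolvents of $A^{\pm\{1,2\}}$. By \eqref{eq:poinc}, the inequality holds with $h_N=\eta^2\,\E\|G^+-G^-\|_\HS^2$. The difference $G^+-G^-$ has rank at most $2$ and norm at most $2/\eta$. Together with the resolvent identity and \eqref{eq:ward}, this gives
\begin{equation}\label{eq:edge}
\eta\|G^+-G^-\|_\HS\le\min\Big(\sqrt8,\ \sqrt{\Im G^+_{11}\Im G^-_{22}}+\sqrt{\Im G^+_{22}\Im G^-_{11}}\Big).
\end{equation}
The bounds $h_N\le8$ and $\int h_N\,dE\le C$ follow.

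By \eqref{eq:ward}, the variables $\Im G^+_{uu}$ are tight with respect to $dE\otimes\PP$. Moreover $G^-=G$ with probability $1-p$. By \eqref{eq:edge}, it remains to show that $q_N(E)=\E[1\wedge\Im G_{11}(E+\ii\eta)]$ satisfies $\int_{[-R,R]\setminus\cA}q_N\,dE\to0$.

Let $q$ be a weak-$*$ limit point of $q_N$ in $L^\infty(\R)$, and let $P_y$ be the Poisson kernel. Since $\Im G_{11}$ is harmonic and $x\mapsto1\wedge x$ is concave,
\[
P_y*q_N(E)\le\E[1\wedge\Im G_{11}(E+\ii\eta+\ii y)].
\]
Hence $P_y*q(E)\le\E[1\wedge\Im X(E+\ii y)]$ for every $y>0$. Letting $y\to0$ gives $q\le\pi\rho$ almost everywhere, and $\rho=0$ almost everywhere outside $\cA$. \qed

\section{Noise sensitivity of the absolutely continuous part}\label{sec:sens}

In this section we work under $\PP_B$, with $X_u=(G_\ii)_{uu}$ and $y_u=\Im X_u$. For $w,w'\in\HH$ we consider
\[
M^{(1)}=tG_wG'_{w'},\qquad M^{(2)}=tG_w^*G'_{w'},\qquad M^{(3)}=t^3(G_wG'_{w'})^*G_wG'_{w'},
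\]
and we set $\theta(M)=\Tr M/(\pi N\rho(E))$. The following lemma is proved in Section \ref{sec:products}.

\begin{lem}\label{lem:products}
For fixed $w,w'$, the following quantities tend to $0$ in probability:
\begin{itemize}
\item[(a)] $(G_w)_{11}-X_1$ and $(G'_w)_{11}-X_1$;
\item[(b)] the $(1,2)$ entries of $G_w$, $G'_w$, $M^{(1)}$, $M^{(2)}$ and $M^{(3)}$;
\item[(c)] $M^{(1)}_{11}$;
\item[(d)] $M_{11}-\theta(M)y_1$, for $M=M^{(2)}$ and $M=M^{(3)}$.
\end{itemize}
\end{lem}

By Harnack's inequality, $\Im(G_w)_{11}\le C_wy_1$. So $\Im(G_w)_{11}$ and $\Im(G'_w)_{11}$ are uniformly integrable. All these statements remain true if the edge $e=\{1,2\}$ is removed from both graphs, since it is absent with probability $1-O(1/N)$.

Let $U=(e_1,e_2)$ and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. If $G$ is the resolvent of a graph without $e$ and $g=U^TGU$, then adding $e$ gives the resolvent
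\begin{equation}\label{eq:woodbury}
G^+=G-GU(J+g)^{-1}U^TG .
\end{equation}
For $G_w$ and $G'_w$, Lemma \ref{lem:products} gives $g-\mathrm{diag}(X_1,X_2)\to0$. By Propositions \ref{prop:tree}(ii) and \ref{prop:local}(ii), the matrix $(J+g)^{-1}$ is tight.

\subsection{Proof of Lemma \ref{lem:two}}

Let $M=tG_{\ii b}^*G'_{\ii a}$ and $\theta=\theta(M)$. The resolvent identity gives
\begin{equation}\label{eq:id}
\frac1N\big(\Tr G'_{\ii a}-\Tr G_{\ii b}^*\big)=\ii(a+b)\pi\rho\,\theta+\frac1{Nt}\Tr(A-A')M .
\end{equation}
Each pair is an edge of $A$ alone, or of $A'$ alone, with probability $r=(1-e^{-t})p(1-p)$. Note that $\binom N2r/(Nt)\to d/2$. Condition on one of these two events for $e=\{1,2\}$ and apply \eqref{eq:woodbury}. The expectation of the last term of \eqref{eq:id} becomes
\begin{equation}\label{eq:scatter}
\Big(\frac d2+o(1)\Big)\,\E\Tr\Big[U^TMU\,\big((J+\bar g)^{-1}-(J+g')^{-1}\big)\Big].
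\end{equation}
Here $g=U^TG_{\ii b}U$, $g'=U^TG'_{\ii a}U$ and $M$ are now computed without the edge $e$.

The two traces in \eqref{eq:scatter} are uniformly integrable. Indeed, each is a sum of two terms bounded by $t\|Ge_u\|\,\|\tilde G^+e_v\|$, with $\{u,v\}=\{1,2\}$. Here $G$ is one of the two resolvents and $\tilde G^+$ is the other one with $e$ added. The variable $t\|Ge_u\|^2$ is uniformly integrable, and $t\|\tilde G^+e_v\|^2$ is bounded in $L^1$ by \eqref{eq:ward}.

By Lemma \ref{lem:products}, $U^TMU-\theta\,\mathrm{diag}(y_1,y_2)\to0$ in probability. The $(1,1)$ entry of $(J+\mathrm{diag}(X_1,X_2))^{-1}$ is $(X_1-1/X_2)^{-1}$. Hence the trace in \eqref{eq:scatter} equals
\[
2\ii\,\theta\,\big(\psi(X_1,X_2)+\psi(X_2,X_1)\big)+o(1),\qquad\psi(X_1,X_2)=\frac{y_1(y_2+|X_2|^2y_1)}{|1-X_1X_2|^2}\le1 .
\]

The variable $\theta$ is uniformly integrable and invariant under relabelling of the vertices. We may thus average $\psi$ over all pairs of vertices. By Proposition \ref{prop:local}(ii) and \eqref{eq:Gamma}, the expression \eqref{eq:scatter} equals $\ii\pi\rho\,\Gamma\,\E\theta+o(1)$ in $L^1(B)$. The imaginary part of \eqref{eq:id} now reads
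\[
2\pi\rho=\pi\rho\,(a+b+\Gamma)\,\Re\E\theta+o(1)\qquad\text{in }L^1(B).
\]
Since $\frac t{\pi N}\Tr G_{\ii b}^*G'_{\ii a}=\rho\,\theta$, this is the claim. \qed

\subsection{Proof of Lemma \ref{lem:conc}}

Given $A$, the entries of $A'$ are independent. Their variances are at most $t$ on the edges of $A$, and at most $tp$ elsewhere. Let $\mathsf D$ be the change in $G'_\ii$ caused by adding $e=\{1,2\}$ to $A'^{-e}$. By the Efron--Stein inequality, the quantity in the lemma is at most $C\,\E_B[Z^++Z^-]$, where
\[
Z^\pm=\sup\ t^2\sum_v|\langle v,\mathsf Dv\rangle|^2 .
\]
The supremum is over orthonormal families of eigenvectors of $A^{\pm e}$ with eigenvalues in $[E-Lt,E+Lt]$. As $Z^\pm\le t^2\|\mathsf D\|_\HS^2\le8$, it suffices to prove that $Z^\pm\to0$ in probability.

Below, $G_w$ and $G'_\ii$ are computed without $e$, and $g'=U^TG'_\ii U$. By \eqref{eq:woodbury} and \eqref{eq:ward},
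\[
Z^\pm\le C\|(J+g')^{-1}\|^2\sum_{u=1,2}\Im(G'_\ii)_{uu}\ \sup_v\,t|\langle v,G'_\ii e_u\rangle|^2 ,
\]
where $v$ ranges over the unit eigenvectors of $A^{\pm e}$ in the same window. The factors in front of the supremum are tight.

Fix $\delta>0$ and a finite $\delta$-net of $[-L,L]$. For each $v$ there is a point $x$ of the net such that, with $w=x+\ii\delta$,
\[
t|\langle v,G'_\ii e_u\rangle|^2\le2\delta^2\,t^3\|G^\pm_wG'_\ii e_u\|^2 .
\]
We have $t^3\|G_w^-G'_\ii e_u\|^2=M^{(3)}_{uu}$ with $w'=\ii$. The same holds for $G_w^+$ up to $o(1)$. Indeed, by \eqref{eq:woodbury} and Lemma \ref{lem:products}(b,c),
\[
t^{3/2}\|(G_w^+-G_w^-)G'_\ii e_u\|\le\sqrt t\,\|G_wU\|\,\|(J+U^TG_wU)^{-1}\|\,\|U^TM^{(1)}e_u\|\to0 .
\]
Finally, since $\|G'_\ii\|\le1/t$,
\[
\theta(M^{(3)})\le\frac{t\|G_w\|_\HS^2}{\pi N\rho}=\frac{\Im\Tr G_w}{\pi N\rho\,\delta}=\frac1\delta+o(1).
\]
The last equality follows from Lemma \ref{lem:products}(a), uniform integrability and Proposition \ref{prop:local}(iii). By Lemma \ref{lem:products}(d), the supremum over $v$ is at most $2\delta y_u+o(1)$. As $\delta$ is arbitrary, $Z^\pm\to0$. \qed

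\section{Resolvent of graphs with constant average degree}\label{sec:res}

\subsection{A conservation identity}

Let $z=E+\ii\eta$ with $1/N\le\eta\le1$, and set $X_u=G_{uu}(z)$ and $y_u=\Im X_u$. A hat indicates that the vertex $1$ has been deleted; hatted matrices are extended by zero. Let $S$ be the set of neighbours of $1$ in $A$, and $\mathbf b=\sum_{u\in S}e_u$. The set $S$ is independent of all hatted variables. The Schur complement formula gives
\begin{equation}\label{eq:schur}
W:=-\frac1{X_1}=z+\mathbf b^T\hat G\mathbf b,\qquad G=\hat G+X_1(e_1-\hat G\mathbf b)(e_1-\hat G\mathbf b)^T .
\end{equation}

We will use two elementary bounds. Let $M$ be $\eta^{\ell-1}$ times a product of $\ell$ resolvents of $A$ or $A'$, or of their adjoints, at points $E+\eta w$ with fixed $w\in\HH$. Then $M-\hat M$ has bounded rank and norm $O(1/\eta)$. Moreover $\int\|M\|_\HS^2\,dE\le CN/\eta$ by \eqref{eq:ward}, and likewise for $\hat M$. By exchangeability,
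\begin{equation}\label{eq:cavity}
\E_B|M_{22}-\hat M_{22}|\le\frac C{N\eta},\qquad\E_B|M_{12}|+\E_B\Big|\mathbf b^T\hat M\mathbf b-\sum_{u\in S}\hat M_{uu}\Big|\le\frac C{\sqrt{N\eta}} .
\end{equation}

\begin{lem}\label{lem:transport}
Let $(r_u)_{u\ge1}$ be complex functions of $(E,A,A')$, and let $(\hat r_u)_{u\ge2}$ be complex functions of $(E,\hat A,\hat A')$. Assume that both families are equivariant under relabelling, and that $|r_u|\le y_u$ and $|\hat r_u|\le\hat y_u$. Let either $\omega=1$ or $\omega=X_1^2/|X_1|^2$, and set $\tau_u=r_u/y_u$ and
\[
\varepsilon=\eta+\frac1{N\eta}+\E_B\big[1\wedge|r_2-\hat r_2|\big]+\E_B\Big[1\wedge\Big|r_1-\omega|X_1|^2\sum_{u\in S}\hat r_u\Big|\Big].
\]
For a compact set $K\subset\HH$, let $\mathcal K$ be the event $\{X_1,X_2,X_3\in K\}$. Then
\begin{equation}\label{eq:tr1}
\E_B\big[|\tau_1-\tau_2|^2;\mathcal K\big]\le C\varepsilon^c .
\end{equation}
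If $\omega=X_1^2/|X_1|^2$, then moreover
\begin{equation}\label{eq:tr2}
\E_B\big[|\tau_1|^2;\mathcal K\big]\le C\varepsilon^c .
\end{equation}
The constants depend only on $d$, $B$ and $K$.
\end{lem}

\begin{proof}
\emph{Step 1: approximations.} Write $Y\simeq Y'$ if $\E_B[1\wedge|Y-Y'|]\le C\varepsilon^c$. Call $Y$ \emph{tame} if $\PP_B(|Y|>L)\le CL^{-c}$ for all $L\ge1$. Truncating at a small power of $1/\varepsilon$ shows that $\simeq$ is preserved by products of tame variables, and by inversion when the inverses are tame. If $Y\simeq Y'$ are bounded, their expectations differ by $O(\varepsilon^c)$.

Set $Z=z+\hat X_2+\sum_{u\in S}\hat X_u$. By \eqref{eq:weak}, the variables $X_u$, $\hat X_u$, $W$, $1/(W+X_2)$ and $1/Z$ are tame. By \eqref{eq:schur}, \eqref{eq:cavity} and the definition of $\varepsilon$,
\[
X_2\simeq\hat X_2,\quad r_2\simeq\hat r_2,\quad W+X_2\simeq Z,\quad\Im W\simeq\sum_{u\in S}\hat y_u,\quad|W|^2r_1\simeq\omega\sum_{u\in S}\hat r_u .
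\]

\emph{Step 2: conservation.} The weight
\[
\kappa=\frac{y_1y_2}{|1-X_1X_2|^2}=\frac{y_2\Im W}{|W+X_2|^2}\le\frac14
\]
is symmetric in the vertices $1$ and $2$. Therefore $\E_B[\kappa|\tau_1|^2]=\E_B[\kappa|\tau_2|^2]$, that is,
\[
\E_B\Big[\frac{y_2}{|W+X_2|^2}\,\frac{\big||W|^2r_1\big|^2}{\Im W}\Big]=\E_B\Big[\frac{\Im W}{|W+X_2|^2}\,\frac{|r_2|^2}{y_2}\Big].
\]
The function $(r,y)\mapsto|r|^2/y$ is Lipschitz on the cone $\{|r|\le y\}$, with value $0$ at the origin. By Step 1, we may replace all variables by their hatted counterparts. The integrands remain bounded by $1$, so the error is $O(\varepsilon^c)$.

At a further cost $O(1/N)$, we replace the vertex $2$ and the elements of $S$ by independent uniform vertices $u_0,u_1,\dots,u_D$ of $\{2,\dots,N\}$, where $D=|S|$. Write $a_j=\hat y_{u_j}$ and $\zeta_j=\hat r_{u_j}/a_j$. With sums over $1\le j\le D$, we obtain
\[
\E_B\Big[\frac{a_0}{|Z|^2}\,\frac{|\sum_ja_j\zeta_j|^2}{\sum_ja_j}\Big]=\E_B\Big[\frac{a_0|\zeta_0|^2\sum_ja_j}{|Z|^2}\Big]+O(\varepsilon^c).
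\]
Now $Z$ is symmetric in $u_0,\dots,u_D$. Exchanging $u_0$ and $u_j$ turns the right-hand expectation into $\E_B[a_0|Z|^{-2}\sum_ja_j|\zeta_j|^2]$. Subtracting, we get
\[
\E_B\Big[\frac{a_0}{|Z|^2\sum_ja_j}\sum_{1\le j<l\le D}a_ja_l|\zeta_j-\zeta_l|^2\Big]\le C\varepsilon^c .
\]
All terms are nonnegative. We keep only the event that $D=2$ and $\hat X_{u_0},\hat X_{u_1},\hat X_{u_2}\in K$. On this event, the coefficient of $|\zeta_1-\zeta_2|^2$ is bounded below. This proves \eqref{eq:tr1} for the hatted variables. Applying it to a slightly larger compact set and using Step 1 gives \eqref{eq:tr1}.

\emph{Step 3: rotation.} Let $\omega=X_1^2/|X_1|^2$ and $\hat\tau_u=\hat r_u/\hat y_u$. The event $|S|=1$ has probability bounded below. On it, $S=\{u\}$ with $u$ uniform, and $X_1=-1/(z+\hat X_u)$.

If $\hat X_u\in K$, then $X_1$ lies in a fixed compact subset of $\HH$. Hence $|\omega-1|\ge c$, and $\tau_1\simeq\omega\hat\tau_u$ on this event. Applying \eqref{eq:tr1} with a larger compact set gives
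\[
\E_B\big[|\omega\hat\tau_u-\hat\tau_2|^2;\ |S|=1,\ \hat X_u,\hat X_2,\hat X_3\in K\big]\le C\varepsilon^c .
\]
By Step 2, the same bound holds with $\omega$ replaced by $1$. It therefore holds for $|\omega-1|^2|\hat\tau_u|^2$. This gives \eqref{eq:tr2} for the hatted variables, and we remove the hats as before.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

We apply Lemma \ref{lem:transport} to $r_u=\eta(G^2)_{uu}$, for which $|r_u|=|\eta\,\partial_\eta X_u|\le y_u$. By \eqref{eq:schur},
\[
r_1=X_1^2\big(\eta+\eta\,\mathbf b^T\hat G^2\mathbf b\big).
\]
With $\omega=X_1^2/|X_1|^2$, the bounds \eqref{eq:cavity} and the tameness of $X_1$ give $\varepsilon\le C(\eta+(N\eta)^{-1})^c$. For a smooth function $\Phi$ with compact support in $\HH^3$, the bound \eqref{eq:tr2} then yields
\[
\E_B\big|\eta\,\partial_\eta\Phi(X_1,X_2,X_3)\big|\le C\big(\eta^c+(N\eta)^{-c}\big).
\]
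Integrating against $d\eta/\eta$, we find for $1/N\le\eta\le\eta''\le1$
\begin{equation}\label{eq:frozen}
\E_B\big|\Phi(X_1,X_2,X_3)-\Phi(X''_1,X''_2,X''_3)\big|\le C\big((\eta'')^c+(N\eta)^{-c}\big),
\end{equation}
where $X''_u=G_{uu}(E+\ii\eta'')$.

Choose $\eta''\to0$ so slowly that $\eta''\ge\max(\eta,\eta')$ and (ii) holds at $\eta''$. This is possible by the convergence for fixed $z$. We claim that $X_1-X_1''\to0$ in probability. The same then holds for $\eta'$, and (i) and (ii) follow.

Let $K\subset\HH$ be compact, and let $\chi$ be a smooth cutoff in $\HH^3$ equal to $1$ on $K^3$. We apply \eqref{eq:frozen} to $\chi$ and to $x_1\chi(x_1,x_2,x_3)$. This gives $X_1-X_1''\to0$ on the event $\{X''_1,X''_2,X''_3\in K\}$.

By (ii) at $\eta''$ and Proposition \ref{prop:tree}(ii), the proportion of vertices with $X''_u\in K$ is bounded below, outside an event whose limiting probability is small for large $K$. Averaging over the labels $2$ and $3$, we obtain the convergence on $\{X''_1\in K\}$ outside that event.

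If the component of $1$ has at most $n$ vertices, then for almost every $E$ both $X_1$ and $X_1''$ converge to the same real number. By Proposition \ref{prop:tree}(ii), the two cases together have limiting probability arbitrarily close to $1$ for large $K$ and $n$. The claim follows.

For (iii), the variable $\Im X_1\ge0$ converges in law to $\Im X(E)$ under $\PP_B$. Since $B$ is closed and contained in $\cA$, Proposition \ref{prop:tree}(i) gives
\[
\limsup\int_B\E\Im X_1\,dE\le\pi\mu(B)=\pi\mu_\ac(B)=\int_B\E\Im X(E)\,dE .
\]
Together with Fatou's lemma, this shows that the means converge. This implies uniform integrability. \qed

\subsection{Proof of Lemma \ref{lem:products}}\label{sec:products}

Here $\eta=t$. Part (b) is contained in \eqref{eq:cavity}.

\emph{Part (a).} The function $\varphi(w)=(G_w)_{11}$ maps $\HH$ to itself. It satisfies $|\varphi(w)|\le C_w|\varphi(\ii)|$ locally uniformly, and $\varphi(\ii)$ is tight. By Proposition \ref{prop:local}(i), $\varphi(\ii a)-\varphi(\ii)\to0$ for each $a>0$. Montel's theorem extends this to every $w\in\HH$. The same argument applies to $G'$.

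It remains to compare the two graphs. The expected rank of $A-A'$ is $O(tN)$, so
\[
\E\big|G_{11}(E+\ii\sqrt t)-G'_{11}(E+\ii\sqrt t)\big|\le C\sqrt t .
\]
We conclude by Proposition \ref{prop:local}(i).

\emph{Parts (c) and (d).} Let $M$ be one of the three matrices. By \eqref{eq:ward} and (a), $|M_{11}|\le C_0y_1+o(1)$ in probability, for a constant $C_0$. Let $r_u$ be the point of the disc $\{|r|\le y_u\}$ closest to $M_{uu}/C_0$, and define $\hat r_u$ in the same way. Then $r_1-M_{11}/C_0\to0$, and by \eqref{eq:cavity} also $\hat r_2-\hat M_{22}/C_0\to0$ and $r_2-\hat r_2\to0$.

With probability $1-O(t)$, the vertex $1$ has the same neighbours in $A$ and $A'$. On this event, write $\xi=(G_w)_{11}$ and $\xi'=(G'_{w'})_{11}$. Formula \eqref{eq:schur} gives
\[
M^{(1)}_{11}=\xi\xi'\big(t+\mathbf b^T\hat M^{(1)}\mathbf b\big),\qquad M^{(2)}_{11}=\bar\xi\xi'\big(t+\mathbf b^T\hat M^{(2)}\mathbf b\big).
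\]
By (a) and \eqref{eq:cavity}, Lemma \ref{lem:transport} applies with $\varepsilon\to0$. We take $\omega=X_1^2/|X_1|^2$ for $M^{(1)}$, and $\omega=1$ for $M^{(2)}$.

As in the previous proof, we can remove the auxiliary vertices from the event $\mathcal K$, by averaging over their labels. For a fixed $\delta>0$, the event $\{X_u\notin K,\ y_u\geq\delta\}$ has small limiting probability when $K$ is large. Since $|\tau_u|\le1$, the bound \eqref{eq:tr2} gives (c). Likewise, \eqref{eq:tr1} gives
\begin{equation}\label{eq:QE}
M_{11}y_2-M_{22}y_1\to0\quad\text{in probability}
\end{equation}
for $M=M^{(2)}$.

For $M^{(3)}$, formula \eqref{eq:schur} gives
\[
t^{3/2}G_wG'_{w'}e_1=-\xi'\,t^{3/2}\hat G_w\hat G'_{w'}\mathbf b+M^{(1)}_{11}\,\sqrt t\,(e_1-\hat G_w\mathbf b).
\]
The norm of the last vector tends to $0$ by (c) and \eqref{eq:ward}. Hence $M^{(3)}_{11}=|X_1|^2\,\mathbf b^T\hat M^{(3)}\mathbf b+o(1)$. Lemma \ref{lem:transport} applies with $\omega=1$, and \eqref{eq:QE} holds for $M^{(3)}$ too.

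Finally, $y_2$ and $M_{22}$ are uniformly integrable, while $y_1$ and $M_{11}$ are tight. We may therefore average \eqref{eq:QE} over the label $2$. With Proposition \ref{prop:local}(iii), this gives (d). \qed

\section{The Poisson Galton--Watson tree}\label{sec:tree}

\subsection{Proof of Proposition \ref{prop:tree}}

\paragraph{Step 1: the set $\cA$.}
A function from $\HH$ to $\HH$ has finite nonzero boundary values almost everywhere. Applied to $X$ and to $X_1-1/X_2$, this shows that for almost every $E$, almost surely, $X(E)$ is finite and nonzero and $X_1(E)X_2(E)\ne1$.

The function $\E\Re(e^{-\ii\pi/4}\sqrt X)$ is positive and harmonic, and it dominates $\E|X|^{1/2}/\sqrt2$. Hence, for almost every $E$,
\begin{equation}\label{eq:half}
\sup_{0<\eta\le1}\E|X(E+\ii\eta)|^{1/2}<\infty .
\end{equation}

Let $\cA$ be the set of $E$ with these properties and with $0<\rho(E)<\infty$, from which we remove a Lebesgue-null set carrying the Lebesgue-singular part of $\mu$. Then $\mu_o^\ac(\R\setminus\cA)=0$ almost surely, and $\mu$ is absolutely continuous on $\cA$. In particular, $\cA$ contains no eigenvalue of a finite tree, since these are atoms of $\mu$.

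Fix $E\in\cA$. By \eqref{eq:rec}, $X(E)$ is real if and only if all the $X_c(E)$ are real. So $\PP(X(E)\in\R)<1$ is a fixed point of the offspring generating function, and it equals the extinction probability. As $X(E)$ is real on finite trees, this proves (ii). We may assume $d>1$ from now on.

\paragraph{Step 2: a negative moment.}
Fix $E\in\cA$ and $z=E+\ii\eta$. In this step we condition on $T$ being infinite. With $W=-1/X$, set
\[
Q=\frac{1+|X|^2}{\Im X}=\frac{1+|W|^2}{\Im W}.
\]
We show that $\limsup_{\eta\to0}\E Q^\beta<\infty$ for some $\beta=\beta(E)>0$.

Let $n_\infty\ge1$ be the number of children of the root with an infinite subtree. Their variables $Q_1,\dots,Q_{n_\infty}$ are independent copies of $Q$. The sum $F$ of the $X_c$ over the other children is independent of all these variables. By \eqref{eq:rec},
\[
Q\le2(1+|z+F|^2)\,Q_1\quad\text{if }n_\infty=1,\qquad Q\le(1+|W|^2)\,(Q_1\wedge Q_2)\quad\text{if }n_\infty\ge2 .
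\]
By \eqref{eq:half}, $\E|F|^{1/2}$ and $\E|W|^{1/2}$ are bounded uniformly in $\eta\le1$. Also $\PP(n_\infty=1)<1$. For $\beta\le1/12$ small enough, H\"older's inequality therefore gives a constant $\vartheta<1$ such that
\[
\E Q^\beta\le\vartheta\,\E Q^\beta+C\big(\E(Q_1\wedge Q_2)^{3\beta/2}\big)^{2/3}.
\]
For any $L>0$,
\[
\E(Q_1\wedge Q_2)^{3\beta/2}\le L^{3\beta/2}+\big(\E[Q^{3\beta/4};Q>L]\big)^2\le L^{3\beta/2}+(\E Q^\beta)^{3/2}\,\PP(Q>L)^{1/2}.
\]
By (ii), $Q$ has a finite limit as $\eta\to0$. So we can choose $L$ such that $C\,\PP(Q>L)^{1/3}\le(1-\vartheta)/2$ for all small $\eta$. Since $\E Q^\beta<\infty$ for each $\eta>0$, the claim follows.

\paragraph{Step 3: vertices with many infinite branches.}
If $n_\infty\ge n$, then
\[
\Im X\le\frac1{\Im W}\le\prod_{c=1}^nQ_c^{1/n}.
\]
Let $\cA_n$ be the set of $E\in\cA$ for which $\E[(\Im X(E+\ii\eta))^2;n_\infty\ge n]$ stays bounded as $\eta\to0$. By Step 2, $\cA=\bigcup_n\cA_n$.

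For $E\in\cA_n$, uniform integrability gives
\[
\E[\Im X(E+\ii\eta);n_\infty\ge n]\to\E[\Im X(E);n_\infty\ge n].
\]
Thus the measures $\E[\mu_o;n_\infty\ge n]$ and $\E[\mu_o^\ac;n_\infty\ge n]$ have the same Lebesgue derivative almost everywhere on $\cA_n$. Both are absolutely continuous on $\cA$, so $\E[\mu_o^\sing(\cA_n);n_\infty\ge n]=0$.

By unimodularity, almost surely $\mu_v^\sing(\cA_n)=0$ at every vertex $v$ whose removal leaves at least $n$ infinite components. If $T$ is infinite, it almost surely contains such a vertex.

\paragraph{Step 4: propagation to all vertices.}
Let $\mathcal N\subset\cA$ be a fixed Lebesgue-null set. Then $\mu(\mathcal N)=0$. By unimodularity, the spectral projection of $T$ on $\mathcal N$ vanishes almost surely.

The components $T_c$ of $T\setminus\{o\}$ are independent copies of $T$. The singular spectrum of $T_c$ in $\cA$ is carried by a Lebesgue-null set $\mathcal N_c\subset\cA$ which depends only on $T_c$. By Fubini's theorem, almost surely the spectral projection of $T_{c'}$ on $\mathcal N_c$ vanishes for all $c'\ne c$. By unimodularity, the same holds for the components of $T\setminus\{v\}$, for every vertex $v$.

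Let $A_T$ be the adjacency operator of $T$, and let $\mathcal H$ be its singular spectral subspace in $\cA_n$. We claim that if $\mathcal H\perp e_v$, then $\mathcal H\perp e_c$ for each neighbour $c$ of $v$.

Since $\mathcal H$ reduces $A_T$, it is also orthogonal to $A_Te_v=\sum_ce_c$. Let $A_T^{(v)}$ be the operator obtained by deleting the edges at $v$. The difference $A_T-A_T^{(v)}$ vanishes on $\mathcal H$ and has its range in $\mathcal H^\perp$. So $\mathcal H$ also reduces $A_T^{(v)}$, with the same restriction. For $\psi\in\mathcal H$, it follows that
\[
\psi\,1_{T_c}=1_{\mathcal N_c}(A_T^{(v)})\,\psi\in\mathcal H .
\]
This vector is orthogonal to $\sum_{c'}e_{c'}$, which means that $\psi(c)=0$. The claim follows.

By Step 3 and connectedness, $\mathcal H=\{0\}$ almost surely when $T$ is infinite. The same is true for finite $T$ by Step 1. Since $n$ is arbitrary, $\mu_o^\sing(\cA)=0$ almost surely. \qed

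\subsection{Proof of Corollary \ref{cor:large}}\label{sec:large}

By Theorem \ref{thm:sens} with $f=1$, it suffices to show that $\mu_\ac(\R)\to1$ as $d\to\infty$. Set $Y(z)=\sqrt d\,X(\sqrt d\,z)$. Then $Y=-1/(z+\Sigma)$, where $\Sigma=d^{-1}\sum_cY_c$.

Fix $E\in(-2,2)$, and let $z=E+\ii\eta$ with $0<\eta\le1$. Let $m$ be the root of $m(z+m)=-1$ in $\HH$. There is $c_0\in(0,1)$ such that $\Im m\ge c_0$ and the other root has imaginary part at most $-c_0$. Set $q(\eta)=\E[1\wedge|Y-m|]$.

Suppose that $q(\eta)\le c_0/4$. Then $\Im Y\ge c_0/2$ with probability at least $1/2$. Outside an event of probability $e^{-cd}$, we thus have $\Im\Sigma\ge c_0/8$, and hence $|Y|\le8/c_0$. The last bound also holds when $\eta=1$, without any assumption on $q$.

In either case, $\Sigma=\zeta+o(1)$ in probability, where $\zeta=\E[Y;|Y|\le8/c_0]$. It follows that $\zeta(z+\zeta)=-1+o(1)$. As $\Im\zeta\ge0$, we get $\zeta=m+o(1)$, and then $q(\eta)=o(1)$. These errors are uniform in $\eta$.

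Since $q$ is continuous on $(0,1]$, we conclude that $\sup_\eta q(\eta)\to0$ as $d\to\infty$. Along any sequence $d\to\infty$, Fatou's lemma gives
\[
\liminf\mu_\ac(\R)\ge\frac1\pi\int_{-2}^2\Im m(E)\,dE=1 . \qquad\qed
\]

\end{document}
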